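\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\Sym}{\nabla^{\rm s}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\vx}{{\bf x}}
\newcommand{\vu}{{\bf u}}
\newcommand{\vm}{{\bf m}}
\newcommand{\vw}{{\bf w}}
\newcommand{\ve}{{\bf e}}
\newcommand{\cs}{\mathfrak{c}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sN}{\mathcal{N}}
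\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\sgn}{{\rm sign}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\name}[1]{\textsc{#1}}
\renewcommand{\rho}{\varrho}

\begin{document}

\title{Oleinik's Criterion Selects Shock Fronts of Arbitrary Strength for the Multi-Dimensional Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In two or more space dimensions, a shock of the barotropic Euler equations shares its initial data with infinitely many other admissible weak solutions. Criteria based on maximal dissipation or least action can prefer these other solutions. We prove that a local criterion does select the shock: an upper bound on the symmetric gradient of the velocity, which is the multi-dimensional form of Oleinik's condition. Every smooth shock front, planar or curved, is the only bounded, vacuum-free admissible weak solution with its data which satisfies such a bound. This holds in every dimension, for every convex pressure law and for shocks of any strength. The competing solution is not assumed to be close to the shock or to have a front, and no regularity is imposed on its density.

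The main step is a regularity theorem. A solution with one-sided Lipschitz velocity which is close to a planar shock splits into two phases, separated by a sharp interface. This allows us to apply Majda's linear theory to weak solutions.
\end{abstract}

\bigskip

\noindent\textbf{Keywords:} Barotropic Euler Equations, Admissibility Criteria, Oleinik Condition, Shock Fronts, Weak-Strong Uniqueness, Riemann Problem

\bigskip

\noindent\textbf{MSC (2020) codes:} 35L67 (primary), 35A02, 35Q31, 76N10 (secondary)

\tableofcontents

\section{Introduction} \label{sec:intro}

\subsection{The Barotropic Euler System and the Selection Problem}

We study the system
\begin{equation} \label{eq:euler}
	\partial_t \rho + \Div \vm = 0, \qquad \partial_t \vm + \Div(\rho\,\vu\otimes\vu) + \nabla p(\rho) = 0
\end{equation}
for $\vx=(\vx',x_n)\in\R^n$, $n\geq 2$. Here $\rho$ is the density, $\vm$ the momentum and $\vu=\vm/\rho$ the velocity. We write $U=(\rho,\vm)$. The pressure is assumed to satisfy
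\begin{equation} \label{eq:pressure}
	p\in C^\infty(\R^+), \qquad p'>0, \qquad p''\geq 0,
\end{equation}
which includes $p(\rho)=\rho^\gamma$ for all $\gamma\geq 1$.

\subsubsection{Admissible Weak Solutions}

\begin{defn} \label{defn:adm}
	A bounded function $U$ on $(0,T)\times\R^n$ with ${\rm ess\,inf}\,\rho>0$ is an \emph{admissible weak solution} with data $U_0$ if \eqref{eq:euler} and the energy inequality
	$$
		\partial_t\Big(\tfrac12\rho|\vu|^2+P(\rho)\Big) + \Div\Big[\Big(\tfrac12\rho|\vu|^2+P(\rho)+p(\rho)\Big)\vu\Big]\leq 0, \qquad P(\rho)=\rho\int_1^\rho \frac{p(r)}{r^2}\dd r,
	$$
	hold against test functions in $C^\infty_{\rm c}([0,T)\times\R^n)$ (non-negative ones for the inequality), with the initial terms given by $U_0$.
\end{defn}

Such solutions are not unique, as \name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DelSze10} showed by convex integration. The standard test case is the Riemann problem, with two constant states separated by a hyperplane. If its one-dimensional self-similar solution consists of rarefaction waves, then there is no other admissible weak solution \cite{CheChe07,FeiKre15}. If it contains a shock, then there are infinitely many \cite{ChiDelKre15,ChiKre14,ChiKre18,KliMar18}.

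\subsubsection{Criteria Which Reject the Classical Solution}

One would like an additional criterion which keeps the shock and discards the other solutions. Several candidates have failed this test. \name{Chiodaroli}-\name{Kreml}~\cite{ChiKre14} showed that the entropy rate criterion of \name{Dafermos}~\cite{Dafermos73} can reject the self-similar solution. \name{Markfelder}~\cite{Markfelder24} proved the same for the local maximal dissipation criterion, using the single shock
\begin{equation} \label{eq:example}
	n=2,\qquad p(\rho)=\rho^2, \qquad (\rho_-,\vm_-)=\big(1,(0,\tfrac32\sqrt5)\big), \qquad (\rho_+,\vm_+)=\big(4,(0,0)\big).
\end{equation}
The least action criteria of \name{Gimperlein}-\name{Grinfeld}-\name{Knops}-\name{Slemrod}~\cite{GGKS25,GGKS26} reject the self-similar solution for suitable data as well, see \name{Markfelder}-\name{Pellhammer}~\cite{MarPel25,MarPel26}. The purpose of this paper is to give a criterion which passes the test for a shock of any strength.

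\subsubsection{The Oleinik Criterion}

We write $\Sym\vu=\frac12(\nabla\vu+\nabla\vu^\top)$.

\begin{defn} \label{defn:oleinik}
	A weak solution satisfies the \emph{Oleinik criterion} if there is a constant $\alpha\geq0$ such that
	\begin{equation} \label{eq:oleinik}
		\Sym\vu\leq\alpha\id
	\end{equation}
	in the sense of distributions. Equivalently, $\big(\vu(t,\vx_1)-\vu(t,\vx_2)\big)\cdot(\vx_1-\vx_2)\leq\alpha|\vx_1-\vx_2|^2$ for a.e. $t,\vx_1,\vx_2$.
\end{defn}

So fluid particles may approach each other at any rate, but they may separate only at a bounded relative rate. Condition \eqref{eq:oleinik} is local and Galilean invariant, and it does not refer to other solutions. Across a compressive shock with unit normal $\nu$, the singular part of $\nabla\vu$ is a negative multiple of $\nu\otimes\nu$. Hence \eqref{eq:oleinik} allows any number of such shocks, in any position, as well as compression waves with unbounded gradient.

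\begin{defn} \label{defn:front}
	A \emph{shock front} on $[0,T]$ is a weak solution of the form
	$$
		\ov U=\ov U_\pm \quad\text{ for } \pm z>0, \qquad z:=x_n-\varphi(t,\vx'),
	$$
	with the following properties.
	\begin{itemize}
		\item The functions $\ov U_\pm$ and $D\varphi$ are smooth and bounded on $[0,T]\times\R^n$, as are all their derivatives, and $\inf\ov\rho_\pm>0$.
		\item On $\{z=0\}$ the gas flows from $\{z<0\}$ into $\{z>0\}$, and $\inf(\ov\rho_+-\ov\rho_-)>0$.
	\end{itemize}
	We speak of a \emph{planar shock} if $\ov U_\pm$ and $D\varphi$ are constant.
\end{defn}

Solutions of this kind were constructed for short times by \name{Majda}~\cite{Majda83a,Majda83b}, starting from compatible piecewise smooth data. They are admissible and satisfy \eqref{eq:oleinik}. Our main result is the following.

\begin{thm} \label{thm:main}
	Let $n\geq2$, let $p$ satisfy \eqref{eq:pressure} and let $\ov U$ be a shock front on $[0,T]$. Then $\ov U$ is the only admissible weak solution with data $\ov U(0,\cdot)$ which satisfies the Oleinik criterion.
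\end{thm}

Neither the strength of the shock, nor the size of the competing solution, nor its constant $\alpha$ is restricted.

\begin{cor} \label{cor:main}
	\begin{enumerate}
		\item If the self-similar solution of a Riemann problem consists of one shock, then the Oleinik criterion selects it for all times. This applies in particular to \eqref{eq:example}.
		\item Let $\ov U$ be a shock front. Let $U_k$ be admissible weak solutions for which $\rho_k$, $1/\rho_k$, $\vu_k$ and the constants in \eqref{eq:oleinik} are uniformly bounded. If their data converge to $\ov U(0,\cdot)$ in $L^1_\loc$, then $U_k\to\ov U$ in $L^1_\loc$.
	\end{enumerate}
\end{cor}

\begin{rem}
	The matrix inequality \eqref{eq:oleinik} cannot be replaced by its trace. The solutions in \cite[Sect.~4]{Markfelder24} for the data \eqref{eq:example} have constant density in each of five regions. By the continuity equation, $\Div\vu$ is carried by the four interfaces. It is given there by the jumps of the second component of the subsolution's velocity, which takes the decreasing values $3.35$, $0.92$, $0.21$, $0.005$, $0$ (rounded). So all these solutions satisfy $\Div\vu\leq0$.
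\end{rem}

\begin{rem} \label{rem:scope}
	Thm.~\ref{thm:main} is a weak-strong uniqueness theorem and not a well-posedness theory for general data. Vortex sheets and centered rarefaction waves violate \eqref{eq:oleinik}, so for some data no solution satisfies the criterion. Moreover we do not treat reference solutions with intersecting shocks, such as the two-shock solutions in \cite{ChiKre14}.
\end{rem}

\subsection{The Approach Developed in This Paper}

\subsubsection{Earlier Uniqueness Results}

In one dimension, \name{Oleinik}~\cite{Oleinik57} proved uniqueness for the $p$-system under a one-sided bound, see also \name{LeFloch}-\name{Xin}~\cite{LefXin93}. \name{Hurd}~\cite{Hurd70} extended her duality method to second order equations in several dimensions, under convexity assumptions on the coefficients and one-sided bounds in time. The multi-dimensional Euler system is not of that form. The relative entropy method reaches one-dimensional shocks, see \name{DiPerna}~\cite{DiPerna79} and \name{Leger}-\name{Vasseur}~\cite{LegVas11}.

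In several dimensions, \name{Feireisl}-\name{Ghoshal}-\name{Jana}~\cite{FGJ19} obtain weak-strong uniqueness from a \emph{lower} bound on $\Sym\ov\vu$ and Besov regularity. This covers rarefactions and excludes shocks. The uniqueness in Majda's theory holds among piecewise smooth solutions with one front. Recently \name{Chen}-\name{Cheng}-\name{Vasseur}-\name{Wang}~\cite{CCVW26} studied uniqueness and stability of the planar shock among vanishing viscosity limits, which is a restriction on how a solution is generated. We are not aware of an earlier local condition that was shown to single out a multi-dimensional Euler shock among bounded weak solutions.

\subsubsection{Idea of the Proof}

We linearize around $\ov U$ and measure the difference in $H^{-1}$. Majda's estimate controls this norm by the $L^2$ norm of the quadratic remainder. For general weak solutions this is useless. For a one-sided Lipschitz field $\vw$, however, one has an interpolation inequality of the type
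\begin{equation} \label{eq:idea}
	\big\||\vw|^2\big\|_{L^2}\lesssim\alpha\|\vw\|_{H^{-1}},
\end{equation}
in the spirit of the pointwise inequalities in \cite{MazSha99}. With \eqref{eq:idea} the estimate would close for short times. There are two obstacles. First, \eqref{eq:oleinik} says nothing about the density. Second, \eqref{eq:idea} breaks down near the shock, where the competing solution could be smeared out or split into many waves.

We remove the first obstacle by a ${\rm BMO}$ estimate for the density. The second one is the core of the paper. We show that the competing solution has a sharp interface, and that its deviation from $\ov U_\pm$ grows at most like a small negative power of the distance to this interface. This is proved by blow-up, in the manner of \name{Simon}~\cite{Simon97}. The blow-up limits turn out to be one-dimensional, so that Oleinik's original argument can be used to classify them.

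\subsection{Outline of This Paper}

Sect.~\ref{sec:general} contains general properties of solutions which satisfy \eqref{eq:oleinik}. In Sect.~\ref{sec:liouville} we prove a one-dimensional Liouville theorem, and in Sect.~\ref{sec:regularity} the regularity theorem. Thm.~\ref{thm:main} and Cor.~\ref{cor:main} are proved in Sect.~\ref{sec:uniqueness}. Two auxiliary facts are placed in the appendices.

\section{Solutions with One-Sided Lipschitz Velocity} \label{sec:general}

\subsection{Preliminaries}

All solutions satisfy $1/M\leq\rho\leq M$ and $|\vu|\leq M$ with a fixed $M$. An \emph{$\alpha$-solution} is a weak solution of \eqref{eq:euler} which satisfies these bounds and \eqref{eq:oleinik}. The energy inequality is not part of this notion. Rescaling a space-time ball of radius $s$ to unit size turns $\alpha$ into $\alpha s$.

The letters $C$ and $c$ denote large and small positive constants, and $a\lesssim b$ means $a\leq Cb$. Constants may depend on $n$, $p$, $M$ and the shock front under consideration. For planar shocks they are uniform on compact families. Suprema are essential suprema.

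Each solution is considered up to some final time $t_{\rm f}$. For a space-time point $X$ with $t\leq t_{\rm f}$, we denote by $B(X,s)$ the open Euclidean ball of radius $s$ around $X$, intersected with $\{t\leq t_{\rm f}\}$. This is a convex set which contains at least half of the ball.

\subsection{The Velocity Controls the Density}

\begin{lemma} \label{lemma:density}
	Let $U$ be an $\alpha$-solution in $B(X,2s)$, let $\rho_B$ be the mean of $\rho$ over $B=B(X,s)$, and let $\vw\in\R^n$ with $|\vw|\leq M$. Then
	\begin{align}
		\fint_B|\rho-\rho_B| &\lesssim \Big(\fint_{B(X,2s)}|\vu-\vw|^2\Big)^{1/2}+\alpha s, \label{eq:density1}\\
		\Big(\fint_B|\rho-\rho_B|^4\Big)^{1/4} &\lesssim \sup_{B(X,2s)}|\vu-\vw|+\alpha s. \label{eq:density4}
	\end{align}
\end{lemma}

\begin{proof}
We may take $s=1$. Let $\delta$ be the right-hand side of \eqref{eq:density1}. By Lemma~\ref{lemma:monotone}, applied at each time, the measure $\nabla\vu$ has mass $\lesssim\delta$ in $B(X,\frac32)$. We use the commutator of \cite{DiPLio89}. If $\rho_\sigma=\rho\ast\phi_\sigma$ is a mollification in space, then
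$$
	(\partial_t+\vu\cdot\nabla)\rho_\sigma(t,\vx)=\int\rho(t,\vx_1)\big(\vu(t,\vx)-\vu(t,\vx_1)\big)\cdot\nabla\phi_\sigma(\vx-\vx_1)\dd\vx_1,
$$
and this has norm $\lesssim\delta$ in $L^1(B)$. Multiplying by $p'(\rho_\sigma)$ and letting $\sigma\to0$, we find that $\mu:=\partial_tp+\Div(p\,\vu)$ is a measure of mass $\lesssim\delta$ in $B$, where $p=p(\rho)$. Together with \eqref{eq:euler} this gives
$$
	\nabla p=-\partial_t\big(\rho(\vu-\vw)\big)-\Div\big(\rho(\vu-\vw)\otimes\vu\big), \qquad \partial_tp=\mu-\Div\big(p\,(\vu-\vw)\big)-\vw\cdot\nabla p.
$$
Let $f\in L^\infty(B)$ have mean zero. Bogovskii's theorem \cite[Sect.~III.3]{Galdi} yields $Z\in W^{1,n+2}_0(B)$ with ${\rm div}_{t,\vx}Z=f$ and $\|Z\|_{L^\infty}+\|DZ\|_{L^2}\lesssim\|f\|_{L^\infty}$. Testing the two identities with $Z$ gives $|\int_Bpf|\lesssim\delta\|f\|_{L^\infty}$. So the mean oscillation of $p(\rho)$ on $B$ is $\lesssim\delta$. Since $p$ is bi-Lipschitz on $[1/M,M]$, \eqref{eq:density1} follows.

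Estimate \eqref{eq:density4} follows from \eqref{eq:density1} on all smaller balls and the John-Nirenberg inequality, after even reflection across $t=t_{\rm f}$.
\end{proof}

\subsection{Compactness}

We always work with the representative of $U$ which is weakly continuous in time.

\begin{lemma} \label{lemma:compact}
	Every sequence $U_k$ of $\alpha$-solutions has a subsequence which converges in $L^1_\loc$ to an $\alpha$-solution $U$. Moreover $\vu_k(t_k,\cdot)\to\vu(t,\cdot)$ in $L^1_\loc$ whenever $t_k\to t\leq t_{\rm f}$ and each $t_k$ avoids a null set depending on $U_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:euler} a subsequence converges weakly-$\ast$ in space, locally uniformly in time, to some $(\rho,\vm)$. By Lemma~\ref{lemma:monotone} the sequence $\vu_k(t_k,\cdot)$ is precompact in $L^1_\loc$, and each limit $\vw$ satisfies $\rho(t,\cdot)\vw=\vm(t,\cdot)$. This proves the second claim and the strong convergence of $\vu_k$.

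Now cover a compact set by balls of radius $\sigma$ with bounded overlap. On each ball apply \eqref{eq:density1}, with $\vw$ a local mean of $\vu_k$. Summing up, we see that the $L^1$ distance of $\rho_k$ from its local means tends to zero as $\sigma\to0$, uniformly in $k$. Hence $\rho_k$ converges strongly.
\end{proof}

\section{A Liouville Theorem in One Space Dimension} \label{sec:liouville}

After a rotation and a Galilean transformation, a planar shock $S$ is in \emph{standard position}. By this we mean that its front is $\{x_n=0\}$ and its velocities are $v_\pm\ve_n$, with
$$
	\rho_\pm v_\pm=j>0,\qquad jv_\pm+p(\rho_\pm)=\Pi, \qquad \rho_-<\rho_+.
$$
Put $\tau=1/\rho$. By \eqref{eq:pressure} the function $\pi(\tau)=p(1/\tau)$ is decreasing and strictly convex. Thus $g(\tau):=j^2\tau+\pi(\tau)-\Pi$ is strictly convex and vanishes exactly at $\tau_\pm$. In particular the sound speeds $\cs_\pm=\sqrt{p'(\rho_\pm)}$ satisfy the Lax inequalities
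\begin{equation} \label{eq:lax}
	v_->\cs_-,\qquad 0<v_+<\cs_+.
\end{equation}
For the rest of the paper we fix the exponents
$$
	\beta:=\frac34,\qquad\theta:=\frac1{n+5}.
$$

\begin{prop} \label{prop:liouville}
	Let $(\rho,v)$ be a $0$-solution on $(-\infty,0]\times\R$, i.e. $v$ is non-increasing in $x$. Suppose there is a function $\psi$ with $|\psi(t)-\psi(s)|\lesssim(1+|t-s|)^{1-\beta}$ such that
	\begin{equation} \label{eq:tails}
		\sup_{B(X,cd)}|v-v_\pm|+\fint_{B(X,cd)}|\rho-\rho_\pm|\lesssim d^{-\beta}
	\end{equation}
	for all $X=(t,x)$ with $d:=\pm(x-\psi(t))\geq C$. Then $(\rho,v)$ is a translate of $S$.
\end{prop}

\subsection{Step 1: Lagrangian Coordinates}

Define a Lipschitz function $\mu$ by $\mu_x=\rho$, $\mu_t=j-\rho v$ and $\mu(0,\psi(0))=0$. The map $(t,x)\mapsto(t,\mu)$ is bi-Lipschitz. In the new coordinates, particles move along $D:=\partial_t+j\partial_\mu$, and the equations read (see \cite{Wagner87})
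\begin{equation} \label{eq:lagrange}
	D\tau=v_\mu\leq0,\qquad Dv=-\pi(\tau)_\mu.
\end{equation}
With $f:=j\tau-v$ and $g=g(\tau)$, this implies
\begin{equation} \label{eq:fg}
	\tau_t+f_\mu=0,\qquad v_t+(g-jf)_\mu=0,\qquad (j\tau+v)_t+g_\mu=0,\qquad f_t+2jf_\mu=g_\mu.
\end{equation}

Let $\kappa(t):=\mu(t,\psi(t))$. By \eqref{eq:tails}, the gradient of $\mu-\rho_+x$ has mean modulus $\lesssim d^{-\beta}$ on the ball $B\big((t,\psi(t)+d),cd\big)$. Apply Poincar\'e's inequality along a chain of such balls with geometrically growing $d$, up to $d=C(1+|t-s|)$. Do the same at time $s$. The last balls of the two chains overlap, and we obtain
\begin{equation} \label{eq:drift}
	|\kappa(t)-\kappa(s)|\lesssim(1+|t-s|)^{1-\beta}.
\end{equation}

Next we claim that for each fixed $L$,
\begin{equation} \label{eq:pointwise}
	|\tau-\tau_\pm|+|v-v_\pm|\lesssim(1+d)^{-\beta}\qquad\text{ for a.e. }(t,\mu)\text{ with }0<d:=\pm(\mu-\kappa(t))\leq L|t|.
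\end{equation}
Only $\tau$ and large $d$ need an argument. Label the particles by $m=\mu-jt$. Let $\pi^+(m)$ and $\pi^-(m)$ be the averages of the pressure along particle $m$ over $(t,t+c_1d)$ and $(t-c_1d,t)$, where $c_1=c_1(L)$ is small. Consider the labels within distance $c_1d$ of the given one. There $\pi^+$ and $\pi^-$ have Lipschitz constant $\lesssim d^{-1-\beta}$, by the second equation in \eqref{eq:lagrange} and by \eqref{eq:tails}. Their means differ from $p(\rho_\pm)$ by $\lesssim d^{-\beta}$, again by \eqref{eq:tails}. So the same holds pointwise. The pressure is non-decreasing along particle paths, hence it lies between $\pi^-$ and $\pi^+$ at time $t$. This proves \eqref{eq:pointwise}.

\subsection{Step 2: The Fluxes Vanish in the Far Past}

Let $R$ be large, $-3R<t<-2R$ and $|\mu|<\sqrt R$. Follow the particle at $(t,\mu)$ forward and backward for the time $R$. By monotonicity and \eqref{eq:pointwise} we get $\tau_+-CR^{-\beta}\leq\tau\leq\tau_-+CR^{-\beta}$. Since $g\leq0$ on $[\tau_+,\tau_-]$, this gives $g\leq CR^{-3/4}$ at such points.

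Take $\zeta\in C_{\rm c}^\infty((-3,-2);[0,1])$ with $\zeta=1$ on some interval, and set $G(\mu):=\int\zeta(t/R)\,g\dd t$. By \eqref{eq:fg},
$$
	G'(\mu)=\frac1R\int\zeta'(t/R)\,(j\tau+v-2v_\pm)\dd t\qquad\text{ for }\pm\mu>0.
$$
So \eqref{eq:drift} and \eqref{eq:pointwise} give $\int_{-R}^R|G'|\lesssim R^{1/4}$, and also $|G|\lesssim R^{1/4}$ on $(R/2,R)$. Hence $|G|\lesssim R^{1/4}$ on $(-R,R)$. Writing $|g|=2\max\{g,0\}-g$, we deduce
$$
	\int\!\!\int_{|\mu|<\sqrt R}\zeta(t/R)\,|g|\dd\mu\dd t\lesssim R^{3/4}.
$$
Consequently there is $t_R\in(-3R,-2R)$ such that the integral of $|g|$ over $\{|t-t_R|<R^{1/8},\ |\mu|<\sqrt R\}$ is $\lesssim R^{-1/8}$.

Translate the origin to $(t_R,\kappa(t_R))$ and let $R\to\infty$. The translates of $g$ tend to zero in $L^1_\loc(\R^2)$. By \eqref{eq:fg}, every weak-$\ast$ limit of the translates of $f$ is constant along the lines $\mu=2jt+{\rm const}$. By \eqref{eq:drift} and \eqref{eq:pointwise} it decays along these lines. So the translates of $f$ tend to zero weakly-$\ast$.

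\subsection{Step 3: Oleinik's Functional}

We compare the solution with its time translate $(\widetilde\tau,\widetilde v)(t,\mu):=(\tau,v)(t-h,\mu)$, where $0<h<1$. The functions
$$
	\xi:=-\int_{t-h}^tf\dd s,\qquad\eta:=-\int_{t-h}^t(g-jf)\dd s
$$
are Lipschitz, with $\xi_\mu=\tau-\widetilde\tau$ and $\eta_\mu=v-\widetilde v$. They satisfy
$$
	D\xi=\eta_\mu,\qquad D\eta=K\xi_\mu,\qquad K:=-\int_0^1\pi'\big(\lambda\tau+(1-\lambda)\widetilde\tau\big)\dd\lambda.
$$
The function $K$ is bounded above and below by positive constants. Both $\tau$ and $\widetilde\tau$ are non-increasing along $D$, and $\pi$ is convex, so $D(1/K)\leq0$. As in \cite{Oleinik57} we obtain
$$
	D\big(\xi^2+\eta^2/K\big)\leq2(\xi\eta)_\mu.
$$
Integration over a backward cone gives, with a fixed $L$,
\begin{equation} \label{eq:cone}
	\int_{|\mu|<R}(\xi^2+\eta^2)(t,\mu)\dd\mu\lesssim\int_{|\mu|<LR}(\xi^2+\eta^2)(t_R,\mu)\dd\mu\qquad\text{ for }t_R\leq t\leq0.
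\end{equation}
By Step 2 and the Lipschitz bound, $(\xi,\eta)(t_R,\kappa(t_R)+\cdot)\to0$ locally uniformly. By \eqref{eq:pointwise} these functions are dominated by $C(1+|\cdot|)^{-\beta}\in L^2(\R)$ on the range of integration. So the right-hand side of \eqref{eq:cone} tends to zero, and $\xi=\eta=0$.

Since $h$ was arbitrary, $f=g=0$. Hence $\tau\in\{\tau_\pm\}$, $v=j\tau$ and $\tau_t=0$, and moreover $\mu_t=j-\rho v=0$. Thus the solution is steady in the original coordinates and takes only the two states of $S$. As $v$ is non-increasing, Prop.~\ref{prop:liouville} is proved. \qed

\section{Regularity near a Planar Shock} \label{sec:regularity}

\subsection{Excess, Phases and Interface}

Let $\ov U$ be a shock front and $U$ an $\alpha$-solution. We describe points by $X=(y,z)$, where $y=(t,\vx')$ is the \emph{base point}. Balls are still taken in the coordinates $(t,\vx)$. For $\lambda\in\R$ let $\ov U^\lambda:=\ov U_\pm$ for $\pm(z-\lambda)>0$, and define
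$$
	\sE_\lambda(X,s):=\sup_{B(X,s)}\Big(\min\Big\{\frac{|z-\lambda|}s,1\Big\}\,|\vu-\ov\vu^\lambda|\Big)+\fint_{B(X,s)}\min\Big\{\frac{|z-\lambda|}s,1\Big\}\,|\rho-\ov\rho^\lambda|.
$$
We use two special cases:
$$
	\sE(X,s):=\sE_0(X,s),\qquad\sF(X,s):=\sE_{z(X)}(X,s).
$$
So $\sE$ compares $U$ with $\ov U$, while $\sF$ compares $U$ with the copy of $\ov U$ whose front passes through $X$. Both are scale invariant and bounded by a constant $F_\ast$. Moreover
\begin{equation} \label{eq:inclusion}
	\sE_\lambda(X,s)\lesssim(s'/s)^{n+2}\,\sE_\lambda(X',s')\qquad\text{ if }B(X,s)\subseteq B(X',s'),\ s\leq s'.
\end{equation}

Fix a small $c_\ast>0$. A \emph{phase function} is a measurable function $\chi$ with values in $\{+,-\}$ such that $\chi=\pm$ a.e. on $\{|\vu-\ov\vu_\pm|\leq c_\ast\}$. Its \emph{interface} $\Gamma$ is the closed set of points which have no neighborhood in which $\chi$ is a.e. constant. We put
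$$
	V:=U-\ov U_\chi.
$$
The aim of this section is the following result. Constants may depend on $c_\ast$.

\begin{thm} \label{thm:regularity}
	Let $\ov U=S$ be a planar shock whose front contains the origin, and let $\ep>0$. Let $U$ be an $\ep$-solution in $B(0,1)$ with $\sE(0,1)\leq\ep$, and let $\Gamma$ be the interface of a phase function. Then
	$$
		\sF(X,s)\leq C\ep s^{-\theta}\qquad\text{ for all }X\in\Gamma\cap B(0,c)\text{ and all }s\leq c.
	$$
\end{thm}

\subsection{Two Lemmas on the Excess}

The first lemma explains what a bound on $\sF$ means.

\begin{lemma} \label{lemma:interface}
	Let $U$ be an $\alpha$-solution in $B(X_0,2s_0)$, where $X_0\in\Gamma$, and let $|D\ov U_\pm|\leq\alpha$. Assume that
	$$
		\sF(X,s)\leq a(s)\qquad\text{ for all }X\in\Gamma\cap B(X_0,s_0),\ s\leq s_0,
	$$
	where $a$ is non-increasing, $a(s_0)\geq\alpha s_0$, and $a(w)\leq c$ for some $w\leq cs_0$. Then each vertical line through $B(X_0,cs_0)$ meets $\Gamma\cap B(X_0,s_0)$. Let $\psi(y)$ be the $z$-coordinate of the lowest such point over $y$. The following statements hold in $B(X_0,cs_0)$.
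	\begin{enumerate}
		\item If $(y,z),(y',z')\in\Gamma$, $|y-y'|\leq s$ and $w\leq s\leq cs_0$, then $|z-z'|\lesssim s\,a(s)$.
		\item If $X=(y,z)$ and $d:=\pm(z-\psi(y))>0$, then
		$$
			\sup_{B(X,cd)}|\vu-\ov\vu_\pm|+\Big(\fint_{B(X,cd)}|\rho-\ov\rho_\pm|^4\Big)^{1/4}\lesssim a(d).
		$$
		In particular $\chi=\sgn(z-\psi)$ a.e. on $\{|z-\psi|\geq w\}$.
		\item For $1\leq q\leq4$ and $w\leq\sigma\leq cs_0$ we have $\int_{B(X_0,\sigma)}|V|^q\lesssim\sigma^n\big(w+\int_0^\sigma a(s)^q\dd s\big)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\in\Gamma\cap B(X_0,s_0)$ and $w\leq\sigma\leq s_0$. On the part of $B(X,\sigma)$ where $\pm(z-z(X))>\sigma a(\sigma)/c_\ast$, we have $|\vu-\ov\vu_\pm|\leq c_\ast$ and therefore $\chi=\pm$. Hence
\begin{equation} \label{eq:flat}
	|z-z(X)|\lesssim\sigma a(\sigma)\qquad\text{ on }\Gamma\cap B(X,\sigma).
\end{equation}
For $X=X_0$ and $\sigma=s_0$, this shows that the vertical lines connect the two phases, so they meet $\Gamma$.

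(a) Use \eqref{eq:flat} with $\sigma=C(s+|z-z'|)$. Since $a(\sigma)\leq a(s)\leq c$, the term $|z-z'|$ on the right can be absorbed.

(b) The ball $B(X,2cd)$ lies in $B\big((y,\psi(y)),2d\big)$, and the weight in $\sF\big((y,\psi(y)),2d\big)$ is at least $\frac14$ on it. This gives the bound for $\vu$, and the bound for $\rho$ with exponent $1$. Now \eqref{eq:density4} with $\vw=\ov\vu_\pm(X)$ raises the exponent to $4$, because $\alpha d\leq a(d)$.

(c) The layer $\{|z-\psi|\leq w\}$ contributes $\lesssim\sigma^nw$. For $d\geq w$, (a) shows that the layer $\{d\leq|z-\psi|\leq2d\}$ can be covered by $C(\sigma/d)^n$ balls as in (b). So it contributes $\lesssim\sigma^nd\,a(d)^q$. Summing over dyadic $d$ gives the claim.
\end{proof}

The second lemma says that weak smallness implies smallness of the excess. Whenever we consider sequences, we pass to subsequences along which the final times and the fronts converge (possibly to infinity). Time translations of size $o(1)$, which make the final times equal, are suppressed.

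\begin{lemma} \label{lemma:upgrade}
	Let $E_k\to0$. Let $U_k$ be $CE_k$-solutions in $B(0,2)$, and let $\ov U_k$ be uniformly bounded shock fronts with $|D\varphi_k|\lesssim1$ and $|D\ov U_{k,\pm}|+|D^2\varphi_k|\lesssim E_k$. Suppose the following.
	\begin{enumerate}
		\item $\sE(0,2)+\|U_k-\ov U_k\|_{L^1(B(0,1))}\lesssim E_k$.
		\item On $B(0,1)\cap\{|z|\leq\frac12\}$ there are functions $\psi_k(y)$ with $\sup|\psi_k|=o(E_k)$, such that $|\vu_k-\ov\vu_{k,\pm}|\lesssim E_k|z-\psi_k|^{-\beta}$ where $\pm(z-\psi_k)>0$.
		\item $(U_k-\ov U_k)/E_k\to0$ in the sense of distributions in $B(0,2)$, away from the limit front.
	\end{enumerate}
	Then $\sE(0,1)=o(E_k)$.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. On $B(0,1)\cap\{|z|\leq\kappa\}$, (b) gives $|z|\,|\vu_k-\ov\vu_k|\lesssim\kappa^{1-\beta}E_k+o(E_k)$. To see this, distinguish whether $|z|\leq2\sup|\psi_k|$ or not. By (a), the density term in $\sE(0,1)$ receives $\lesssim\kappa E_k$ from this region. So it suffices to show that $\{|z|\geq\kappa\}$ contributes $o(E_k)$.

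We work in $B(0,\frac32)\cap\{|z|>\kappa/2\}$. By (a) and \eqref{eq:density4}, $\vw_k:=(\vu_k-\ov\vu_k)/E_k$ is bounded there, and $(U_k-\ov U_k)/E_k$ is bounded in $L^4$. Subtracting the equations for $U_k$ and $\ov U_k$, we see that the pairings of $(U_k-\ov U_k)/E_k$ with spatial test functions are equicontinuous in time. By (c) they tend to zero uniformly. The same is then true for
$$
	\rho_k\vw_k=\big(\vm_k-\ov\vm_k-\ov\vu_k(\rho_k-\ov\rho_k)\big)/E_k.
$$
Let $t_k$ be any times outside the exceptional null sets. Since $\Sym\vw_k\leq C\id$, the sequence $\vw_k(t_k,\cdot)$ is precompact in $L^1_\loc$ by Lemma~\ref{lemma:monotone}. Weak limits of $\rho_k(t_k,\cdot)$ are positive, so $\vw_k(t_k,\cdot)\to0$. By Lemma~\ref{lemma:monotone} the convergence is locally uniform. Hence $\vw_k\to0$ locally uniformly in space-time, up to the final time.

Now \eqref{eq:density1} shows that the mean oscillation of $(\rho_k-\ov\rho_k)/E_k$ on balls of radius $\sigma$ is $\lesssim\sigma+o(1)$. The means tend to zero by (c). So this function tends to zero in $L^1$.
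\end{proof}

\subsection{Decay of the Excess}

In this subsection $\ov U=S$ is in standard position, so that $z=x_n$. We write $\vu=(\vu',u_n)$.

\begin{lemma} \label{lemma:decay}
	There is $A>1$ with the following property. Let $0<E\leq2F_\ast$ and let $U$ be an $(E/A^2)$-solution in $B(0,2A)$. Assume that $0\in\Gamma$, that $\|\vu'\|_{L^1(B(0,A))}\leq E/A$, and that
	$$
		\sF(X,s)\leq a(s):=Es^{-\beta}+\min\{E,1/A\}\,s^{-\theta}\qquad\text{ for all }X\in\Gamma\cap B(0,A),\ s\leq A.
	$$
	Then $\sF(0,1)\leq E/2$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $U_k$, $S_k$, $E_k$ with $A_k\to\infty$. We may assume that $S_k\to S$ and $E_k\to E_\infty\geq0$. Lemma~\ref{lemma:interface} applies with $s_0=A_k$ and $w_k=CE_k^{1/\beta}$, and yields functions $\psi_k$. Discarding the times $t>2$ changes neither $\sF(0,1)$ nor, up to constants, the conclusions of that lemma. So we may assume that the final times converge to a finite limit.

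\textbf{Case 1: $E_\infty>0$.} By Lemma~\ref{lemma:compact} we obtain a limit $U$ with $\Sym\vu\leq0$ and $\vu'=0$. Evaluating $\Sym\vu$ on $\ve_n+\lambda\ve_i$ for all $\lambda\in\R$ and $i<n$ gives $\partial_iu_n=0$. The tangential momentum equation gives $\partial_ip(\rho)=0$. So $U$ is one-dimensional. By Lemma~\ref{lemma:interface}~(a), (b), it satisfies the assumptions of Prop.~\ref{prop:liouville} with $\psi(t)=\limsup_k\psi_k(t,0)$. Hence $U=S^\lambda$ for some $\lambda$.

By Lemmas~\ref{lemma:compact} and \ref{lemma:monotone}, $\vu_k$ converges locally uniformly away from $\{x_n=\lambda\}$, up to the final time. As $0\in\Gamma_k$, this forces $\lambda=0$. It follows that $\sF(0,1)\to0$, which is a contradiction.

\textbf{Case 2: $E_\infty=0$.} Here $w_k=o(E_k)$ and $a(s)\leq E_k(s^{-\beta}+s^{-\theta})$. By Lemma~\ref{lemma:interface}~(a), a subsequence of $\psi_k/E_k$ converges locally uniformly to a continuous function $\psi_\infty$ with $\psi_\infty(0)=0$. By part (c) of that lemma, $V_k/E_k$ is bounded in $L^{5/4}_\loc$. Since $V_k$ is bounded, this implies $|V_k|^2=o(E_k)$ in $L^1_\loc$. Let $V_\infty$ be a weak limit of $V_k/E_k$. Its tangential momentum components vanish, because $\vu_k'=o(E_k)$ in $L^1_\loc$. Denote its density and normal momentum components by $W=(W_1,W_2)$.

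We subtract the equations for $S_k$ from those for $U_k$, divide by $E_k$ and pass to the limit. The normal fluxes $(j,\Pi)$ agree on the two sides of $S_k$. Writing $[\,\cdot\,]$ for the jump from $-$ to $+$ and $\delta_0$ for the Dirac mass at $x_n=0$, we obtain
\begin{align}
	\partial_t\Big(W-\psi_\infty\begin{pmatrix}[\rho]\\0\end{pmatrix}\delta_0\Big)+\partial_n\Big(\begin{pmatrix}0&1\\\cs_\pm^2-v_\pm^2&2v_\pm\end{pmatrix}W\Big)&=0, \label{eq:lin1}\\
	\nabla'\big(\cs_\pm^2W_1-\psi_\infty[p]\,\delta_0\big)&=0. \label{eq:lin2}
\end{align}
By \eqref{eq:lin2}, $W_1$ and $\psi_\infty$ do not depend on $\vx'$. Average $W$ in $\vx'$ against an arbitrary non-negative test function of unit mass, and write $x=x_n$. In each of the two quadrants $\{\pm x>0,\ t<t_{\rm f}\}$, equation \eqref{eq:lin1} gives
$$
	W=f_1(x-\lambda_1t)\begin{pmatrix}1\\\lambda_1\end{pmatrix}+f_2(x-\lambda_2t)\begin{pmatrix}1\\\lambda_2\end{pmatrix},\qquad\lambda_1=v_\pm-\cs_\pm,\quad\lambda_2=v_\pm+\cs_\pm.
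$$
The linearized velocity is a multiple of $f_2-f_1$, and $W_1=f_1+f_2$. So for $X=(t,x)$ with $|x|\geq1$, Lemma~\ref{lemma:interface}~(b) yields
\begin{equation} \label{eq:lindecay}
	|f_2-f_1|\lesssim|x|^{-\theta},\qquad\fint_{B(X,c|x|)}|f_1+f_2|\lesssim|x|^{-\theta}.
\end{equation}

Follow a line $x-\lambda_1t={\rm const}$ backward in time. By \eqref{eq:lax} it stays in its quadrant, with $|x|\to\infty$ and $x-\lambda_2t\to+\infty$. So in each quadrant $f_1$ is a constant, which is the limit of $f_2$ at $+\infty$. For $x<0$ we can also follow the lines $x-\lambda_2t={\rm const}$ backward, and find that $f_2$ equals this constant. For $x>0$, $f_2$ tends to this constant as $x\to\infty$. In both quadrants the second bound in \eqref{eq:lindecay} shows that the constant is zero.

Only $f_2$ in the quadrant $x>0$ is left. The second component of \eqref{eq:lin1} says that its flux $\lambda_2^2f_2$ vanishes at $x=0$. Hence $W=0$. Then \eqref{eq:lin1} gives $\partial_t\psi_\infty=0$, so $\psi_\infty=0$.

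Together with Lemma~\ref{lemma:interface}, this verifies the assumptions of Lemma~\ref{lemma:upgrade}. We conclude that $\sF(0,1)=\sE(0,1)=o(E_k)$, which is a contradiction.
\end{proof}

\subsection{Proof of the Regularity Theorem (Thm.~\ref{thm:regularity})}

A rotation and a Galilean transformation preserve \eqref{eq:oleinik} and distort balls by a bounded factor. By \eqref{eq:inclusion} we may therefore assume that $S$ is in standard position. We may also assume that $\ep$ is small, since $\sF\leq F_\ast$.

\subsubsection{Step 1: Preliminary Bounds}

The assumption gives $|x_n|\,|\vu-v_\pm\ve_n|\leq\ep$ for $\pm x_n>0$. Hence $|x_n|\lesssim\ep$ on $\Gamma\cap B(0,1)$, and with $N:=n+2$,
\begin{equation} \label{eq:crude}
	\sF(X,s)\leq C_0\ep s^{-N}\qquad\text{ for }X\in\Gamma\cap B(0,\tfrac14),\ s\leq\tfrac18.
\end{equation}
Next we claim that
\begin{equation} \label{eq:tangential}
	|\vu'|\lesssim\ep|x_n|^{-\theta}\qquad\text{ a.e. in }B(0,\tfrac12).
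\end{equation}
Fix a time, a point $\vx^0$ and a tangential vector $\ve=\pm\ve_l$, $l<n$. Define
$$
	\vx^{i+1}:=\vx^i-\lambda_i\ve+x_n^i\ve_n,\qquad\lambda_i:=c|x_n^i|^\theta,
$$
until $|x_n^i|\geq\frac1{16}$. The height doubles in each step, so all points stay in $B(0,1)$ if $c$ is small. The one-sided bound for the pair $\vx^i,\vx^{i+1}$ gives
$$
	\lambda_i\big(\vu(\vx^i)-\vu(\vx^{i+1})\big)\cdot\ve\leq|x_n^i|\,\big|u_n(\vx^i)-u_n(\vx^{i+1})\big|+2\ep\leq4\ep.
$$
At the last point we have $|\vu'|\leq16\ep$. Dividing by $\lambda_i$ and summing proves \eqref{eq:tangential}.

\subsubsection{Step 2: Iteration}

Let $K\geq A^2$ be a large constant, and set
$$
	w_k:=2^{-k/\beta},\qquad b_k(s):=\max\big\{K\ep s^{-\theta},\,F_\ast(w_k/s)^\beta\big\}.
$$
We show by induction that
\begin{equation} \label{eq:induction}
	\sF(X,s)\leq b_k(s)\qquad\text{ for }X\in\Gamma\cap B(0,R_k),\ s\leq\tfrac18,
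\end{equation}
with radii $\frac14=R_0\geq R_1\geq\ldots\geq\frac18$. For $k=0$ this is trivial. We carry out the step from $k$ to $k+1$ as long as
\begin{equation} \label{eq:continue}
	K\ep\,w_{k+1}^{-\theta}\leq1/A.
\end{equation}

Given $s$, put $E:=F_\ast(w_k/s)^\beta$. We have to show $\sF(X,s)\leq\max\{K\ep s^{-\theta},E/2\}$. This is trivial if $s\leq w_{k+1}$. It follows from \eqref{eq:induction} if $K\ep s^{-\theta}\geq E$, and from \eqref{eq:crude} if $C_0\ep s^{-N}\leq E/2$. In the remaining case we have $E\leq2F_\ast$, $K\ep s^{-\theta}\leq\min\{E,1/A\}$ and
$$
	s\leq s_k:=\min\Big\{(\mu_k/K)^{\frac1{\beta-\theta}},\,(2C_0/\mu_k)^{\frac1{N-\beta}}\Big\},\qquad\mu_k:=F_\ast2^{-k}/\ep.
$$
Splitting the sum at $\mu_k=\sqrt K$, we see that $\sum_ks_k\to0$ as $K\to\infty$, uniformly in $\ep$. So we may set $R_{k+1}:=R_k-2As_k$.

Let $X\in\Gamma\cap B(0,R_{k+1})$ and rescale $B(X,s)$ to $B(0,1)$. The rescaled function is an $\ep s$-solution, and $\ep s\leq E/K\leq E/A^2$. By \eqref{eq:tangential}, its tangential velocity has norm $\lesssim A^{n+1}\ep s^{-\theta}\leq A^{n+1}E/K$ in $L^1(B(0,A))$. This is at most $E/A$ if $K$ is large. The remaining assumption of Lemma~\ref{lemma:decay} is \eqref{eq:induction}. Hence $\sF(X,s)\leq E/2$, which completes the induction step.

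At the first $k$ for which \eqref{eq:continue} fails, we have $w_k^\theta\lesssim\ep$. Since $\theta<\beta$,
$$
	\min\big\{F_\ast,F_\ast(w_k/s)^\beta\big\}\leq F_\ast(w_k/s)^\theta\lesssim\ep s^{-\theta}.
$$
So \eqref{eq:induction} and $\sF\leq F_\ast$ prove the theorem. \qed

\section{Uniqueness of Shock Fronts} \label{sec:uniqueness}

\subsection{The Linearized Problem in a Negative Norm}

Let $\ov U$ be a shock front and write $y=(y_0,\ldots,y_{n-1})$ with $y_0=t$. Let $F_0(U)=U$, and let $F_1,\ldots,F_n$ be the fluxes in \eqref{eq:euler}. In the coordinates $(y,z)$ the system reads
$$
	\sum_a\partial_aF_a(U)+\partial_zF_z(y,U)=0,\qquad F_z:=F_n-\sum_a\partial_a\varphi\,F_a,
$$
where $a$ runs from $0$ to $n-1$. Let $A_a$ and $A_z$ be the Jacobians of $F_a$ and $F_z$ at $\ov U$, and let $b_a(y):=[F_a(\ov U)]$. By \eqref{eq:lax}, $A_z$ is invertible for $0<|z|\leq z_0$ if $z_0$ is small. We set $B_a:=A_aA_z^{-1}$.

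An isentropic shock is uniformly stable in the sense of Majda if $(v_+/\cs_+)^2(\rho_+/\rho_--1)<1$, see \cite{Majda83a} or \cite[Chap.~15]{BenSer07}. The left-hand side equals $[p]/(\rho_+\cs_+^2)$, which is at most $1-\rho_-/\rho_+$ because $p$ is convex. So the basic linear estimate holds for all our shock fronts. We recall it in its local in time form. All norms are $L^2$ norms over $\{t<T\}$ unless indicated otherwise.

\begin{thm}[\name{Majda}~\cite{Majda83a}, see also {\cite{Metivier01} and \cite[Chap.~12]{BenSer07}}] \label{thm:majda}
	Let $z_0$ and $T$ be small. Let $W(y,z)$ be supported in $\{|z|\leq z_0\}$ and of class $H^1$ on both sides of $\{z=0\}$. Let $\vartheta(y)$ be of class $H^1$, and let both vanish for $t<0$. Then
	$$
		T^{-1/2}\|W\|+\|\vartheta\|_{H^1}\lesssim T^{1/2}\Big\|\sum_aA_a\partial_aW+A_z\partial_zW\Big\|_{L^2(z\neq0)}+\Big\|[A_zW]-\sum_ab_a\partial_a\vartheta\Big\|_{L^2(z=0)}.
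	$$
\end{thm}

We need a version with one derivative less. Since our solutions do not decay in $\vx'$, we use the weights $\omega:=\exp(-\sqrt{1+|\vx'-\vx_0'|^2})$. Constants do not depend on $\vx_0'\in\R^{n-1}$.

\begin{prop} \label{prop:linear}
	Let $Z$, $N_a$ and $\psi(y)$ be bounded and vanish for $t<0$, with $Z$ and $N_a$ supported in $\{|z|\leq z_0\}$. Suppose that for $t<T$
	\begin{equation} \label{eq:linear}
		\partial_zZ+\sum_a\partial_a(B_aZ)-\sum_a\partial_a(b_a\psi)\,\delta_{z=0}=\sum_a\partial_aN_a.
	\end{equation}
	If $T$ is small, then for each weight $\omega$ we can write $Z=\sum_a\partial_aG_a+H$, where $G$ and $H$ vanish for $t<0$ and
	$$
		\|\omega G\|+\|\omega H\|+\|\omega\psi\|\lesssim\sqrt T\,\|\omega N\|.
	$$
\end{prop}

\begin{proof}
Let $\Lambda:=\partial_t+(1-\Delta')^{1/2}$, acting on functions of $y$ which vanish for $t<0$. By the Fourier transform in $\vx'$, $\Lambda^{-1}$ maps $L^2$ to $H^1$ with norm $\lesssim1$, and to $L^2$ with norm at most $T$. If $B$ is smooth with bounded derivatives, then the commutator $[\Lambda,B]$ is bounded on $L^2$. Consequently
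$$
	\big\|\Lambda^{-1}\partial_a(B\Lambda f)-\partial_a(Bf)\big\|+\big\|\Lambda^{-1}(B\Lambda f)\big\|\lesssim\|f\|.
$$
Multiply \eqref{eq:linear} by $\omega$. This creates zero order terms with the smooth and bounded coefficients $\partial_a\omega/\omega$. Then apply $\Lambda^{-1}$. For $Y:=\Lambda^{-1}(\omega Z)$ and $\vartheta:=\Lambda^{-1}(\omega\psi)$ we obtain
$$
	\Big\|\partial_zY+\sum_a\partial_a(B_aY)\Big\|_{L^2(z\neq0)}\lesssim\|\omega N\|+\|Y\|,\qquad\Big\|[Y]-\sum_ab_a\partial_a\vartheta\Big\|\lesssim\|\vartheta\|\leq T\|\omega\psi\|.
$$
In particular $Y$ is of class $H^1$ on both sides. Apply Thm.~\ref{thm:majda} to $W=A_z^{-1}Y$, and note that $\|\omega\psi\|\lesssim\|\vartheta\|_{H^1}$. For small $T$ the lower order terms can be absorbed, which gives
$$
	T^{-1/2}\|Y\|+\|\omega\psi\|\lesssim T^{1/2}\|\omega N\|.
$$
Finally $\omega Z=\partial_tY+(1-\Delta')(1-\Delta')^{-1/2}Y$. Dividing by $\omega$ yields the desired representation.
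\end{proof}

\subsection{Proof of Thm.~\ref{thm:main}}

Let $U$ be an admissible weak solution with data $\ov U(0,\cdot)$ which satisfies \eqref{eq:oleinik}. From now on constants may also depend on $\alpha$.

By Lemma~\ref{lemma:extension}, $\ov U$ extends to a shock front for slightly negative times. We extend $U$ by $\ov U$. Suppose $U\neq\ov U$, and let $t_\ast$ be the largest time such that $U=\ov U$ for $t<t_\ast$. We translate $t_\ast$ to zero. From now on $T$ denotes a small positive time, which serves as the final time. We will show that $U=\ov U$ for $t<T$, contradicting the choice of $t_\ast$.

\subsubsection{Step 1: Stopping Balls}

Let $L$ be large. If $|z|>Lt>0$, then $(y,z)$ is the vertex of a backward cone of dependence in which $\ov U$ is smooth. By local weak-strong uniqueness for Lipschitz solutions (see \cite[Chap.~5]{Dafermos} or \cite{Wiedemann18}),
\begin{equation} \label{eq:wedge}
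	U=\ov U\qquad\text{ outside the wedge }\{|z|\leq Lt\}.
\end{equation}
This is the only place where the energy inequality is used. Outside the wedge put $\chi:=\sgn\,z$. Inside let $\chi=\pm$ according to which of $\ov\vu_\pm$ is closer to $\vu$. This is a phase function near the front. Every vertical line meets its interface $\Gamma$, and we denote the $z$-coordinate of the lowest intersection point by $\psi(y)$. Then $\psi$ is measurable, $|\psi|\leq LT$, and $\psi=0$ for $t\leq0$.

Call $\ell>0$ a \emph{bad radius} at $X$ if $\sE(X,\ell)>\ell$. Here the differences in $\sE$ are set to zero for all $t<0$. By \eqref{eq:wedge} we have $\sE(X,\ell)\lesssim T/\ell$, so bad radii are $\lesssim\sqrt T$. At each $X$ with a bad radius, choose one, $\ell_X$, which exceeds half their supremum. Vitali's covering lemma gives points $X_i$ and radii $\ell_i=\ell_{X_i}$ with the following properties.
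\begin{itemize}
	\item The balls $B(X_i,2\ell_i)$ are disjoint.
	\item $\sE(X_i,\ell_i)>\ell_i$, and $\sE(X_i,s)\leq s$ for all $s\geq2\ell_i$.
	\item Every $X$ with a bad radius lies in some $B(X_i,6\ell_i)$ such that $\sE(X,s)\leq s$ for all $s\geq4\ell_i$.
\end{itemize}
At almost every point without a bad radius we have $U=\ov U$ and $V=0$. So it suffices to show that there are no balls. Assume there are some, and define
$$
	I:=\sup_{\vx_0'}\sum_i\omega(X_i)^2\ell_i^{\,n+5},\qquad R:=\sup_i\ell_i\lesssim\sqrt T,\qquad h:=R^{1/\theta}=R^{n+5}.
$$
The balls are disjoint and lie in $\{|t|+|z|\lesssim\sqrt T\}$. Hence $0<I<\infty$, and clearly $h\lesssim I$. We will prove $I\lesssim\sqrt T\,I$, which is impossible for small $T$.

\subsubsection{Step 2: Upper Bounds}

We first record how Thm.~\ref{thm:regularity} is used. Let $y$ and $0<\ell\lesssim\sqrt T$ be such that
\begin{equation} \label{eq:good}
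	\sE\big((y,0),s\big)\lesssim s\qquad\text{ for all }s\geq\ell.
\end{equation}
If $(y,z)\in\Gamma$, then \eqref{eq:good} with $s=\max\{\ell,2|z|\}$ gives $|z|\lesssim s^2$. Since $|z|\leq LT$ is small, this means
\begin{equation} \label{eq:height}
	|z|\lesssim\ell^2.
\end{equation}
Let $S$ be the planar shock which is tangent to $\ov U$ at $(y,0)$. In $B((y,0),C\ell)$ the states and slopes of $S$ and $\ov U$ differ by $\lesssim\ell$. So the excesses with respect to $S$ and $\ov U$ differ by $\lesssim\ell$, both for $\sE((y,0),C\ell)$ and for every $\sF(X,s)$ with $B(X,s)$ in that ball. After rescaling, Thm.~\ref{thm:regularity} applies with $\ep$ comparable to $\ell$. It shows that Lemma~\ref{lemma:interface} holds around the points of $\Gamma$ over $y$, with
\begin{equation} \label{eq:modulus}
	a(s)=C\ell^{1+\theta}s^{-\theta},\qquad w=\ell^{1/\theta},
\end{equation}
and with $s_0$ any fixed multiple of $\ell$.

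\textbf{The difference $V$.} We claim that
\begin{equation} \label{eq:Vbound}
	\int_{B(X_i,6\ell_i)}|V|^4\lesssim\ell_i^{\,n+5},\qquad\text{ and hence }\qquad\int\omega^2|V|^4\lesssim I.
\end{equation}
If $|z(X_i)|\geq C\ell_i$ with a large $C$, then the weight in $\sE(X_i,12\ell_i)$ equals $1$. In this case $V=U-\ov U$ on the ball, and the claim follows from \eqref{eq:density4}. Otherwise \eqref{eq:good} holds at the base point of $X_i$ with $\ell=\ell_i$, by \eqref{eq:inclusion}. Then the claim follows from Lemma~\ref{lemma:interface}~(c) with \eqref{eq:modulus}, because $4\theta<1$ and $1/\theta\geq5$.

\textbf{The interface.} Let $r(y)$ be the supremum of $h$ and of all $\ell_i$ with $(y,0)\in B(X_i,6\ell_i)$. Then $h\leq r\leq R$, and \eqref{eq:good} holds with $\ell=r(y)$. Moreover $\int_{\{t>-2\}}\omega^2r^5\dd y\lesssim I$. Define
$$
	b(y,s):=\min\big\{r(y)^{1+\theta}s^{-\theta},\,r(y)^2/s\big\}.
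$$
For $s\geq h$ we have $b\leq R$. Furthermore $\int_0^\infty b(y,s)^4\dd s\lesssim r(y)^5$. By \eqref{eq:height} we have $|\psi|\lesssim r^2$. Together with Lemma~\ref{lemma:interface}~(a) for $s\leq\max\{r(y),r(y')\}$, this gives
\begin{equation} \label{eq:psi}
	|\psi(y)-\psi(y')|\lesssim s\big(b(y,s)+b(y',s)\big)\qquad\text{ if }s\geq\max\{|y-y'|,h\}.
\end{equation}
In the same way, all points of $\Gamma$ over $y$ lie within $Ch$ of $\psi(y)$. Hence $\chi=\sgn(z-\psi)$ for $|z-\psi|\geq Ch$.

\subsubsection{Step 3: Flattening and Linearization}

Let $\phi$ be a mollifier on $\R^n$ with support in $\{|y|<1,\ y_0>0\}$. Let $\zeta$ be a cut-off which equals $1$ near $0$ and is supported in $(-z_0,z_0)$. We set
$$
	\Psi(y,z):=\zeta(z)\int\psi\big(y-(|z|+h)y'\big)\phi(y')\dd y',\qquad\psi_h:=\Psi(\cdot,0).
$$
Then $\Psi$ is defined for $t\leq T$ and vanishes for $t\leq0$. Put $s=|z|+h$. By \eqref{eq:psi} and $|\psi|\lesssim r^2$, the quantity $|D\Psi|+|\Psi|$ at $(y,z)$ is bounded by $C$ times the average of $b(y,s)+b(y',s)$ over $|y'-y|<s$, $y_0'\leq y_0$. Therefore
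\begin{equation} \label{eq:Psi}
	|D\Psi|\lesssim R,\qquad|\psi_h-\psi|\lesssim h,\qquad\int\omega^2\big(|D\Psi|+|\Psi|\big)^4\lesssim I.
\end{equation}
So $\Theta(y,z):=(y,z+\Psi)$ is bi-Lipschitz, and $\chi\circ\Theta=\sgn\,z$ for $|z|\geq Ch$. Define
$$
	\sN:=|V\circ\Theta|^2+|D\Psi|^2+|\Psi|^2+{\bf 1}_{\{|z|\leq Ch,\ t>0\}}.
$$
By \eqref{eq:Vbound}, \eqref{eq:Psi} and $h\lesssim I$, we have
\begin{equation} \label{eq:Nbound}
	\|\omega\sN\|^2\lesssim I.
\end{equation}

Let $\widetilde U:=U\circ\Theta$. We use a conservative form of the good unknown of \name{Alinhac}~\cite{Alinhac89}. For $z\neq0$ set
\begin{align*}
	W_a&:=(1+\partial_z\Psi)F_a(\widetilde U)-F_a(\ov U)-\partial_z\big(\Psi F_a(\ov U)\big),\\
	Z&:=F_z(\widetilde U)-\sum_a\partial_a\Psi\,F_a(\widetilde U)-F_z(\ov U)+\sum_a\partial_a\big(\Psi F_a(\ov U)\big).
\end{align*}
The terms with $\widetilde U$ form the pull-back of a divergence-free field, so they are divergence-free. The field $(F_a(\ov U),F_z(\ov U))$ is divergence-free, too. The last terms would cancel in the divergence if $\partial_z$ were the distributional derivative. The missing singular part is $\psi_hb_a\delta_{z=0}$. Thus
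\begin{equation} \label{eq:pullback}
	\sum_a\partial_aW_a+\partial_zZ=\sum_a\partial_a(b_a\psi_h)\,\delta_{z=0}.
\end{equation}

For $|z|\geq Ch$ we have $\widetilde U-\ov U=V\circ\Theta+\Psi\partial_z\ov U+O(\Psi^2)$. Inserting this, and using $\sum_a\partial_aF_a(\ov U)=-A_z\partial_z\ov U$, we find
\begin{equation} \label{eq:expansion}
	W_a=A_a(V\circ\Theta)+O(\sN),\qquad Z=A_z(V\circ\Theta)+O(\sN).
\end{equation}
For $|z|\leq Ch$ this holds trivially. Hence $W_a=B_aZ-N_a$ with $|N_a|\lesssim\sN$, and \eqref{eq:pullback} takes the form \eqref{eq:linear} with $\psi_h$ in place of $\psi$.

We apply Prop.~\ref{prop:linear}. By \eqref{eq:expansion}, $(1+\partial_z\Psi)\,V\circ\Theta=A_z^{-1}Z+O(\sN)$. So this function is the divergence of a field with weighted norm $\lesssim\sqrt T\|\omega\sN\|$, plus a term with weighted norm $\lesssim\|\omega\sN\|$. We transform back to the coordinates $(t,\vx)$ by the Piola transform and use \eqref{eq:Nbound}. For each weight $\omega$ this gives
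\begin{equation} \label{eq:weaknorm}
	V={\rm div}_{t,\vx}\,G+H,\qquad\|\omega G\|^2\lesssim TI,\qquad\|\omega H\|^2\lesssim I,\qquad\|\omega\psi\|^2\lesssim TI+h^2\lesssim I.
\end{equation}

\subsubsection{Step 4: Lower Bound and Conclusion}

This step replaces the interpolation inequality \eqref{eq:idea}. Let $D_i:=\{y\,|\,(y,0)\in B(X_i,2\ell_i)\}$. We claim that if $T$ is small, then for every $i$ and every representation $V={\rm div}_{t,\vx}\,G+H$,
\begin{equation} \label{eq:lower}
	\ell_i^{\,n+5}\lesssim\int_{B(X_i,2\ell_i)}\big(|G|^2+\ell_i^2|H|^2\big)+\ell_i\int_{D_i}\psi^2\dd y.
\end{equation}

Suppose not. Then there are times $T_k\to0$ and corresponding balls, with radii $E_k\to0$, for which the right-hand side is $o(E_k^{\,n+5})$. Rescale these balls to unit size, including $\psi$. We check the assumptions of Lemma~\ref{lemma:upgrade}.

First, $\sE(0,2)\leq2E_k$. In particular $V=U-\ov U$ for $|z|\geq CE_k$. The representation of $V$ shows that $V/E_k\to0$ in the sense of distributions. This is assumption (c). If the ball is far from the front, in the sense of Step 2, then (a) is clear and (b) is void. Otherwise Lemma~\ref{lemma:interface} holds with the rescaled versions of \eqref{eq:height} and \eqref{eq:modulus}, that is
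$$
	|\psi|\lesssim E_k,\qquad a(s)=CE_ks^{-\theta},\qquad w=o(E_k).
$$
Its part (c) with $q=1$ gives assumption (a), and its part (b) gives the pointwise bound in (b). By its part (a), the functions $\psi/E_k$ are equicontinuous up to an error $o(1)$. They tend to zero in $L^2$ on the rescaled sets $D_i$. So they tend to zero uniformly over the base points of $B(0,1)\cap\{|z|\leq\frac12\}$, as required in (b).

Lemma~\ref{lemma:upgrade} now gives $\sE(0,1)=o(E_k)$. But $E_k$ was a bad radius, so $\sE(0,1)>E_k$. This proves \eqref{eq:lower}.

Finally we multiply \eqref{eq:lower} by $\omega(X_i)^2$ and sum over $i$. The balls $B(X_i,2\ell_i)$ are disjoint, and so are the sets $D_i$. With \eqref{eq:weaknorm} and $R\lesssim\sqrt T$ we obtain
$$
	\sum_i\omega(X_i)^2\ell_i^{\,n+5}\lesssim\|\omega G\|^2+R^2\|\omega H\|^2+R\|\omega\psi\|^2\lesssim\sqrt T\,I.
$$
Taking the supremum over $\vx_0'$ yields $I\lesssim\sqrt T\,I$. For small $T$ this contradicts $0<I<\infty$, and Thm.~\ref{thm:main} is proved. \qed

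\subsection{Proof of Cor.~\ref{cor:main}}

After a reflection if necessary, the solution in (a) is a planar shock on every time interval. So (a) is a special case of Thm.~\ref{thm:main}.

In (b), Lemma~\ref{lemma:compact} shows that every subsequence has a further subsequence which converges in $L^1_\loc$. The solutions and their data converge strongly and are uniformly bounded. Hence the limit is an admissible weak solution with data $\ov U(0,\cdot)$, and it satisfies \eqref{eq:oleinik}. By Thm.~\ref{thm:main} it equals $\ov U$. \qed

\appendix

\section{One-Sided Lipschitz Vector Fields}

Here $B_r$ denotes the ball of radius $r$ around the origin in $\R^n$.

\begin{lemma} \label{lemma:monotone}
	Let $\vw\in L^\infty(B_2;\R^n)$ satisfy $\Sym\vw\leq\alpha\id$. Then
	$$
		\|\vw\|_{L^\infty(B_1)}+|\nabla\vw|(B_1)\lesssim\|\vw\|_{L^1(B_2)}+\alpha.
	$$
	Consequently, a bounded sequence of such fields with bounded constants $\alpha$ is precompact in $L^1_\loc$. If it converges in $L^1_\loc$, then it converges locally uniformly on each open set on which its limit is continuous.
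\end{lemma}

\begin{proof}
Let $\vx\in B_{3/2}$ be a Lebesgue point with $\vw(\vx)\neq0$, and let $\ve=\vw(\vx)/|\vw(\vx)|$. For a.e. $\vx_1$ with $|\vx_1-(\vx-\ve/4)|<\frac18$, we have
$$
	\tfrac18|\vw(\vx)|\leq\vw(\vx)\cdot(\vx-\vx_1)\leq|\vw(\vx_1)|+\alpha.
$$
Integration in $\vx_1$ gives the $L^\infty$ bound on $B_{3/2}$. The map $\alpha\vx-\vw$ is monotone, and the total variation of a monotone map is locally bounded by a multiple of its oscillation, see \cite[Sect.~5]{AlbAmb99}. This gives the bound on $\nabla\vw$, and hence precompactness. For the last claim, apply the rescaled $L^\infty$ bound to $\vw_k-\vw(\vx)$ on small balls around $\vx$.
\end{proof}

\section{Backward Extension of Shock Fronts}

For planar shocks the following lemma is trivial.

\begin{lemma} \label{lemma:extension}
	Every shock front on $[0,T]$ extends to a shock front on $[-T_1,T]$ for some $T_1>0$.
\end{lemma}

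\begin{proof}
Extend $\varphi$ smoothly to negative times. For $t<0$, define $\ov U_+$ as the local smooth solution of \eqref{eq:euler} on $\R^n$ with data $\ov U_+(0,\cdot)$. Its time derivatives at $t=0$ are determined by the equations. So it matches the given solution to all orders on $\{t=0,\ z\geq0\}$.

By \eqref{eq:lax} the matrix $A_z$ is invertible at $\ov U_-$. Hence for small $t<0$ we can solve the Rankine-Hugoniot condition $F_z(U_-)=F_z(\ov U_+)$ on $\{z=0\}$ for $U_-$. This continues the given trace of $\ov U_-$ smoothly.

The flow in $\{z<0\}$ is supersonic relative to the front. So backward in time, all characteristics enter $\{z<0\}$ through $\{z=0\}$. Prescribing the full state there is a non-characteristic, strictly dissipative boundary condition for the symmetrizable system \eqref{eq:euler}. It is compatible to all orders with the data at $t=0$, because the forward solution is smooth. The standard local theory \cite[Chaps.~10, 11]{BenSer07} gives a smooth solution $\ov U_-$ in $\{z\leq0\}$ for small $t<0$. By finite speed of propagation, the existence time and all bounds are uniform in space. Finally we extend $\ov U_\pm$ smoothly across the front.
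\end{proof}

\end{document}
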